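\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\Cstarred}{\mathrm{C}^*_{\mathrm r}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fitt}{\operatorname{Fitt}}
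\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[$\Cstar$-norms on group rings and toral actions]{Uniqueness of $\Cstar$-norms on group rings and rigidity of toral actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the complex group ring of a virtually polycyclic group has a unique $\Cstar$-norm exactly when an associated action on a torus is rigid. We strengthen the non-uniqueness theorem of Alekseev and Kyed, decide uniqueness up to Hirsch length seven, and find the exact threshold for the groups $\cO_K^m\rtimes\cO_K^\times$ attached to number fields. The main step extends the rigidity theorem of Lindenstrauss and Wang for Cartan actions from two factors to the optimal number of factors.
\end{abstract}

\maketitle

\section{Introduction}

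The group ring $\CC\Gamma$ of a countable group is called \emph{$\Cstar$-unique} if it has only one $\Cstar$-norm, and \emph{$\Cstarred$-unique} if no $\Cstar$-norm lies properly below the reduced one. For amenable groups the two conditions agree. Grigorchuk, Musat and R{\o}rdam \cite{GMR} noted that locally finite groups have $\Cstar$-unique group rings and asked whether any other groups do. Alekseev and Kyed \cite[Theorem A]{AK} ruled out three classes: infinite groups of polynomial growth, torsion free elementary amenable groups that are not icc, and groups with a central element of infinite order. Ozawa then observed that the lamplighter group is a further example (see \cite{Ale,Sca}), and Scarparo \cite{Sca} deduced from Furstenberg's theorem \cite{Fur} that so is the torsion free group $\ZZ[\frac1{pq}]\rtimes\ZZ^2$, for multiplicatively independent $p$ and $q$. Austad and Raum \cite{AR} proved that $\ell^1(\Gamma)$ has a unique $\Cstar$-norm for every virtually polycyclic group, and remarked that the picture for $\CC\Gamma$ remained unclear. In this paper we show that, for these groups, the answer for $\CC\Gamma$ is governed by higher rank dynamics.

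Our results use the following data. Let $A\cong\ZZ^d$, $d\geq1$, be a normal subgroup of $\Gamma$ such that the image of $\Gamma$ in $\GL(A)$ is virtually abelian. In this image choose an abelian subgroup $G$ of finite index which is \emph{neat}, meaning that the eigenvalues of its elements together generate a torsion free group. Put $V=A\otimes\QQ$. A \emph{place} is a pair $v=\{\chi,\bar\chi\}$, where $\chi\colon G\to\CC^\times$ is a joint eigenvalue on $V\otimes\CC$, and its (Lyapunov) \emph{exponent} is $\lambda_v=\log|\chi|$. We regard the exponents as a family indexed by the places. Let $r$ be the dimension of their real span, and let $\ell$ be the length of the socle of the $\QQ G$-module $V$.

\begin{theoremletter}[see Corollaries \ref{cor:fc} and \ref{cor:nonunique}]\label{thm:A}
The group ring of a countable group $\Gamma$ is not $\Cstarred$-unique in each of the following cases:
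\begin{itemize}
\item[(i)] Some element of infinite order has a finite conjugacy class.
\item[(ii)] There is a normal subgroup $A$ as above for which $\ell>r$, or $r\leq1$, or some exponent is zero.
\item[(iii)] $\Gamma$ is infinite and virtually polycyclic of Hirsch length at most four.
\end{itemize}
\end{theoremletter}

Part (i), which is elementary, already contains all three classes of \cite{AK} and removes the use of the Atiyah conjecture made there. Parts (ii) and (iii) also reach icc groups, such as the lattices in $\mathrm{Sol}$.

Now let $\Gamma$ be infinite and virtually polycyclic. It has a torsion free polycyclic normal subgroup $\Lambda$ of finite index whose quotient by the Fitting subgroup $\Fitt(\Lambda)$ is abelian \cite{Seg}. Fix any such $\Lambda$, and form the above data for the centre $A$ of $\Fitt(\Lambda)$.

\begin{theoremletter}[see Theorem \ref{thm:reduction} and Corollary \ref{cor:unique}]\label{thm:B}
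$\CC\Gamma$ is $\Cstar$-unique if and only if every proper closed $\Gamma$-invariant subset of the torus $\widehat A$ lies in the zero set of a non-zero trigonometric polynomial. Moreover:
\begin{itemize}
\item[(i)] If $V$ is simple, then $\CC\Gamma$ is $\Cstar$-unique if and only if $r\geq2$ and no exponent is zero. In Hirsch length at most seven there are no other $\Cstar$-unique cases.
\item[(ii)] If $V$ is semisimple and every family of at most $\ell+1$ exponents is linearly independent, then $\CC\Gamma$ is $\Cstar$-unique.
\end{itemize}
\end{theoremletter}

Thus, when $V$ is semisimple and the exponents are in general position, uniqueness holds for $\ell<r$ and fails for $\ell>r$. We do not decide the dynamical condition in every remaining case. For full unit groups, however, the answer is complete.

\begin{theoremletter}[see Corollary \ref{cor:fields}]\label{thm:C}
Let $K$ be a number field whose unit group has rank $r$, and let $m\geq1$. The group ring of $\cO_K^m\rtimes\cO_K^\times$ is $\Cstar$-unique if and only if
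\[
m<r\quad\text{when $K$ is not a CM field},\qquad 2m<r\quad\text{when $K$ is a CM field}.
\]
\end{theoremletter}

A totally real cubic field with $m=1$ gives a group of Hirsch length five, so Theorem \ref{thm:A}\,(iii) is sharp.

The idea of studying invariant subsets of $\widehat A$ comes from the examples of Ozawa and Scarparo. The key to Theorems \ref{thm:B}\,(ii) and \ref{thm:C} is a new classification of such subsets (Theorem \ref{thm:main}). Irreducible actions were treated by Berend \cite{Ber}; see \cite{LaW} for unit groups. For the diagonal action on $m$ copies of a totally irreducible Cartan action of rank $r$, Lindenstrauss and Wang \cite{LW} settled the case $m=2$: all closed invariant sets are finite unions of cosets of subtori if $r\geq3$, but not if $r=2$. See \cite{Yu} for a related result and \cite{Lin} for a survey. Theorem \ref{thm:main} and Proposition \ref{prop:partition} show that, for arbitrary $m$, this conclusion holds precisely when $m<r$.

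\section{Basic results on $\Cstar$-uniqueness and rigidity}

All discrete groups are countable. We use throughout that $\CC\Gamma$ is $\Cstarred$-unique if and only if it meets every non-zero closed ideal of $\Cstarred(\Gamma)$ non-trivially \cite[Lemma 2.2]{AK}. For a subgroup $A\leq\Gamma$, we write $\cE_A\colon\Cstarred(\Gamma)\to\Cstarred(A)$ for the canonical faithful conditional expectation. If $A$ is abelian, we identify $\Cstarred(A)$ with $C(\widehat A)$.

\begin{defi}
Let $A$ be an abelian group. A subset of $\widehat A$ is \emph{thin} if some non-zero element of $\CC A$ vanishes on it. An action on $A$ by automorphisms is \emph{rigid} if every proper closed invariant subset of $\widehat A$ is thin.
\end{defi}

\begin{prop}\label{prop:necessary}
If $\CC\Gamma$ is $\Cstarred$-unique, then $\Gamma$ acts rigidly on each abelian normal subgroup $A$.
\end{prop}
\begin{proof}
Let $F\subsetneq\widehat A$ be closed and invariant, and put
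\[
J=\{x\in\Cstarred(\Gamma)\mid \cE_A(xg)|_F=0\text{ for all }g\in\Gamma\}.
\]
This is a closed right ideal. It is two-sided because $\cE_A(hxg)=h\cE_A(xgh)h^{-1}$, and non-zero because it contains $C_0(\widehat A\setminus F)$. Take $0\neq x\in J\cap\CC\Gamma$. For some $g$ the element $\cE_A(xg)\in\CC A$ is non-zero, and it vanishes on $F$.
\end{proof}

\begin{cor}\label{cor:fc}
If an element of infinite order in $\Gamma$ has a finite conjugacy class, then $\CC\Gamma$ is not $\Cstarred$-unique.
\end{cor}
\begin{proof}
The conjugacy class generates an infinite, finitely generated normal subgroup $N$ whose centralizer has finite index in $\Gamma$. Hence $Z(N)$ has finite index in $N$, and a suitable power $A$ of $Z(N)$ is a normal subgroup $\ZZ^d$, $d\geq1$, on which $\Gamma$ acts through a finite group. A small closed invariant neighbourhood of $0\in\widehat A$ is proper and is not thin.
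\end{proof}

We turn to a converse of Proposition \ref{prop:necessary}. The vanishing argument in its proof is adapted from the character theory of nilpotent groups \cite{Howe,CM}.

\begin{prop}\label{prop:sufficient}
Let $N\trianglelefteq\Gamma$ be torsion free and nilpotent, and suppose that its centralizer in $\Gamma$ equals $A=Z(N)$. If $\Gamma$ acts rigidly on $A$, then $\CC\Gamma$ is $\Cstarred$-unique.
\end{prop}
\begin{proof}
Let $J$ be a closed ideal with $J\cap\CC\Gamma=0$. The invariant ideal $J\cap C(\widehat A)$ is zero by rigidity. Let $\chi\in\widehat A$ be injective; almost every character is, since $A$ is torsion free. The states of $\Cstarred(\Gamma)/J$ extending $\chi$ form a non-empty compact convex set, invariant under conjugation by the amenable group $N$. Let $\varphi$ be a fixed point. Then $\varphi(ag)=\chi(a)\varphi(g)$ for $a\in A$ and $g\in\Gamma$.

Let $A=Z_1\leq\dots\leq Z_c=N$ be the upper central series, and put $Z_{c+1}=\Gamma$. We show by induction that $\varphi$ vanishes on $Z_i\setminus A$. Let $g\in Z_{i+1}\setminus A$. All its $N$-conjugates lie in $gZ_i$. Suppose infinitely many of them, $g_1,g_2,\dots$, are distinct modulo $A$. Then $\varphi(g_j^{-1}g_k)=0$ for $j\neq k$, so their GNS vectors are orthonormal. As $\varphi(g_j)=\varphi(g)$, Bessel's inequality gives $\varphi(g)=0$.

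Otherwise a finite index subgroup $N_0\leq N$ centralizes $g$ modulo $A$. Roots in $N$ are unique and $g$ does not centralize $N$, so it does not centralize $N_0$. Hence $ngn^{-1}=ag$ for some $n\in N_0$ and some non-trivial $a\in A$. Thus $\varphi(g)=\chi(a)\varphi(g)$, and again $\varphi(g)=0$.

It follows that $\chi\circ\cE_A$ vanishes on $J$ for a dense set of $\chi$. So $\cE_A(x^*x)=0$ for all $x\in J$, and $J=0$.
\end{proof}

The next two lemmas handle finite index. The first uses the essential version of Maschke's theorem (see \cite{Pas}), whose proof we include.

\begin{lem}\label{lem:finite-index}
Let $\Lambda\trianglelefteq\Gamma$ have finite index. If $\Lambda$ is icc and $\CC\Lambda$ is $\Cstarred$-unique, then $\CC\Gamma$ is $\Cstarred$-unique.
\end{lem}
\begin{proof}
Write $B=\Cstarred(\Lambda)$ and $C=\Cstarred(\Gamma)$, and let $J\neq0$ be a closed ideal of $C$. Its weak closure is $pL\Gamma$ for a central projection $p\neq0$. The FC-centre of $\Gamma$ supports $p$ and meets $\Lambda$ trivially. It is therefore finite, so $p\in\CC\Gamma$ and $\cE_\Lambda(p)$ is a non-zero scalar. The closed ideal $I=J+(1-p)C$ is weakly dense in $L\Gamma$. Hence $xI\neq0$ for $x\neq0$, and $I$ meets every non-zero right ideal of $C$.

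We claim that $I$ meets every non-zero right $B$-submodule of $C$, that is, $I$ is essential. Submodules here need not be closed. Choose a submodule $U$ maximal with $I\cap U=0$, so that $I\oplus U$ is essential. For coset representatives $g_1,\dots,g_n$, the submodule $D=\bigcap_i(I\oplus U)g_i$ is essential as well. It is a right ideal of $C$, and $D=I\oplus(D\cap U)$. If $P\colon D\to I$ is the corresponding projection, then $x\mapsto\frac1n\sum_iP(xg_i^{-1})g_i$ is a $C$-linear projection onto $I$. Its kernel is a right ideal meeting $I$ trivially, so $D=I$, as claimed.

In particular $I\cap B\neq0$, so there is $0\neq f\in I\cap\CC\Lambda$. Then $pf\in J\cap\CC\Gamma$, and $\cE_\Lambda(pf)=\cE_\Lambda(p)f\neq0$.
\end{proof}

\begin{lem}\label{lem:permanence}
Let a group $\Delta$ act on $A\cong\ZZ^d$. Rigidity depends only on the module $A\otimes\QQ$ and passes to its submodules. It is unchanged when $\Delta$ is replaced by a finite index subgroup $\Delta'$.
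\end{lem}
\begin{proof}
Suppose $A$ is rigid, $B\leq A$ is invariant, and $F\subsetneq\widehat B$ is closed and invariant. Some $0\neq f\in\CC A$ vanishes on the preimage of $F$, and after translating $f$ we may assume that its constant term is non-zero. Averaging over $B^\perp$ gives a non-zero element of $\CC B$ vanishing on $F$. So $B$ is rigid. Since commensurable lattices embed equivariantly in each other, the first assertion follows.

Rigidity for $\Delta'$ clearly implies rigidity for $\Delta$. Conversely, let $\Delta$ act rigidly. No non-zero element of $A$ has a finite orbit, since the subgroup generated by that orbit would not be rigid (see the proof of Corollary \ref{cor:fc}). Hence $\Delta'$ is ergodic on $\widehat A$, and a proper closed $\Delta'$-invariant set is null. The union of its finitely many $\Delta$-translates is then proper, and so thin.
\end{proof}

\begin{thm}\label{thm:reduction}
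Let $\Gamma$, $\Lambda$ and $A$ be as in Theorem \ref{thm:B}. Then $\CC\Gamma$ is $\Cstar$-unique if and only if $\Gamma$ acts rigidly on $A$.
\end{thm}
\begin{proof}
One direction is Proposition \ref{prop:necessary}. If $\Gamma$ acts rigidly, then so does $\Lambda$. The Fitting subgroup of a polycyclic group is nilpotent and contains its centralizer \cite{Seg}, so $\CC\Lambda$ is $\Cstarred$-unique by Proposition \ref{prop:sufficient}. As $\Lambda$ is torsion free, it is icc by Corollary \ref{cor:fc}. Lemma \ref{lem:finite-index} and amenability finish the proof.
\end{proof}

\section{Lyapunov exponents and non-uniqueness}

\subsection{Neat actions}\label{sec:neat}
An abelian subgroup of $\GL_d(\ZZ)$ is finitely generated, and so is the group generated by its eigenvalues. Its $k$-th powers therefore form a neat subgroup of finite index for suitable $k$. Let $G$ be neat, hence free abelian, and let $V=\QQ^d$. We extend the exponents linearly to $G\otimes\RR$ and record some elementary facts.

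Distinct joint eigenvalues remain distinct on subgroups of finite index. Hence every non-empty open cone in $G\otimes\RR$ contains some $g\in G$ on which they take pairwise distinct values, and the same then holds for all non-zero powers of $g$.

Since $G$ is abelian, every composition factor of $V$ embeds in $V$. A simple submodule can be identified with a number field $K$ on which $G$ acts by units generating $K$, and its places are the archimedean places of $K$. Since determinants are $\pm1$,
\begin{equation}\label{eq:det}
\text{the exponents of a non-zero submodule satisfy a relation with positive coefficients.}
\end{equation}

Suppose $V$ is semisimple. Trace forms identify $V$ with its dual under the transposed action, so rigidity can be tested on $(V\otimes\RR)/L$ for any invariant lattice $L$. For each place $v$ choose $\chi_v\in v$, and put $\KK_v=\RR$ or $\CC$ according as $\chi_v$ is real or not. Then $V\otimes\RR=\bigoplus_vE_v$, where $E_v$ is a $\KK_v$-vector space on which $g$ acts as the scalar $\chi_v(g)$. We fix a norm on each $\KK_v$-space $E_v$ and put $|x|=\max_v|x_v|$. Vectors and their images in the torus are denoted by the same letters.

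\subsection{Two obstructions to rigidity}
In both constructions below, each group element keeps at least one of finitely many projections bounded. This mechanism comes from the examples of Maucourant \cite{Mau} and of Lindenstrauss and Wang \cite{LW}. What we need in addition is that the resulting sets are not thin.

\begin{prop}\label{prop:convex}
Let $V=W_1\oplus\dots\oplus W_k$ with $W_i$ simple, and let $v_i$ be a place of $W_i$. If $0$ lies in the convex hull of $\lambda_{v_1},\dots,\lambda_{v_k}$, then $V$ is not rigid.
\end{prop}
\begin{proof}
Let $X_i$ be a torus belonging to $W_i$, and let $B_i\subsetneq X_i$ be the image of a small closed ball about $0$ in $E_{v_i}(W_i)$. For each $g$ there is $i$ with $\lambda_{v_i}(g)\leq0$, and then $gB_i\subset B_i$. So the closure $F$ of $G(B_1\times\dots\times B_k)$ lies in the proper closed set $\bigcup_i\{x\mid x_i\in B_i\}$.

A trigonometric polynomial vanishing on $F$ vanishes on $\prod_iE_{v_i}(W_i)$ by analyticity. The closure of $E_{v_i}(W_i)$ in $X_i$ is a non-trivial invariant subtorus, hence is $X_i$. So $F$ is not thin.
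\end{proof}

\begin{prop}\label{prop:partition}
Let $K$ be a simple module whose places are partitioned into non-empty sets $\cP_0,\dots,\cP_m$, where $m\geq1$. Assume that
\begin{itemize}
\item[(a)] for every $g\in G$ there is $j$ such that $\lambda_v(g)\leq0$ for all $v\in\cP_j$;
\item[(b)] some $g\in G$ satisfies $\lambda_v(g)<0$ for all $v\notin\cP_0$.
\end{itemize}
Then $K^m$ is not rigid.
\end{prop}
\begin{proof}
Let $X=(K\otimes\RR)/\cO_K$, let $e_j\in K\otimes\RR$ be the idempotent belonging to $\cP_j$, and put $x=(e_1,\dots,e_m)\in X^m$. Let $\pi_1,\dots,\pi_m$ be the coordinate maps and $\pi_0=-(\pi_1+\dots+\pi_m)$. Since $\sum_je_j=1\in\cO_K$, we have $\pi_j(x)=e_j$ for all $j$. The image $B_j\subset X$ of the closed ball of radius $|e_j|$ in $e_j(K\otimes\RR)$ is compact and null. By (a), $\overline{Gx}\subset\bigcup_j\pi_j^{-1}(B_j)$, so this orbit closure is proper.

Suppose that a finite sum $f(y)=\sum_{\xi\in K^m}c_\xi\exp(2\pi i\Tr\sum_j\xi_jy_j)$ vanishes on $Gx$. Let $\Sigma$ be the set of embeddings $\sigma\colon K\to\CC$ whose place lies in some $\cP_{j(\sigma)}$ with $j(\sigma)\geq1$. Choose $g$ as in (b) with the numbers $\sigma(g)$ pairwise distinct. Consider the entire function
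\[
\Phi(z)=\sum_\xi c_\xi\exp\Big(2\pi i\sum_{\sigma\in\Sigma}\sigma(\xi_{j(\sigma)})z_\sigma\Big)=\sum_\alpha b_\alpha z^\alpha,\qquad z\in\CC^\Sigma,
\]
and put $\mu_\alpha=\prod_\sigma\sigma(g)^{\alpha_\sigma}$. Then $\sum_\alpha b_\alpha\mu_\alpha^n=f(g^nx)=0$ for $n\geq0$. Since $\sum|b_\alpha|<\infty$ and $\mu_\alpha\to0$, the function $\sum_\alpha b_\alpha/(1-\mu_\alpha\zeta)$ is meromorphic on $\CC$, and it vanishes identically. Its residues give
\begin{equation}\label{eq:residues}
\sum_{\alpha\colon\mu_\alpha=\mu}b_\alpha=0\qquad\text{for every }\mu.
\end{equation}

By neatness, the $\sigma(g)$ with $\sigma\in\Sigma$ generate a free abelian group. The homomorphism $-\log|\cdot|$ is positive on each of them. Perturbing it and clearing denominators gives a homomorphism to $\ZZ$ whose values $d_\sigma$ at the $\sigma(g)$ are positive and pairwise distinct. As $\sum_\sigma\alpha_\sigma d_\sigma$ depends only on $\mu_\alpha$, \eqref{eq:residues} yields $\Phi((\zeta^{d_\sigma})_\sigma)=0$ for all $\zeta\in\CC$. This reads $\sum_\xi c_\xi e^{P_\xi(\zeta)}=0$, where the $P_\xi$ are distinct polynomials without constant term. Exponentials of such polynomials are linearly independent, so $f=0$.
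\end{proof}

Together with Corollary \ref{cor:fc}, the next result proves Theorem \ref{thm:A}.

\begin{cor}\label{cor:nonunique}
Suppose that $\CC\Gamma$ is $\Cstarred$-unique.
\begin{itemize}
\item[(i)] For every normal subgroup $A$ as in the introduction, $\ell\leq r$, no exponent is zero, and the exponents of each simple submodule span a space of dimension at least two.
\item[(ii)] If $\Gamma$ is infinite and virtually polycyclic, then its Hirsch length is at least five. If it is at most seven, then the module $V$ of Theorem \ref{thm:B} is simple.
\end{itemize}
\end{cor}
\begin{proof}
By Proposition \ref{prop:necessary} and Lemma \ref{lem:permanence}, every submodule of $V$ is rigid. Proposition \ref{prop:convex} with $k=1$ excludes zero exponents. If the exponents of a simple submodule spanned a line, then by \eqref{eq:det} both directions would occur, and Proposition \ref{prop:partition} would apply with $m=1$.

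B\'ar\'any's theorem \cite{Bar} states that if $r+1$ subsets of $\RR^r$ each have $0$ in their convex hull, then one can choose a point from each so that $0$ is in the convex hull of the chosen points. If $\ell>r$, we apply this, using \eqref{eq:det}, to the exponents of $r+1$ simple summands of the socle, and contradict Proposition \ref{prop:convex}. This proves (i).

By (i) and \eqref{eq:det}, every composition factor of $V$ has at least three places, and so has dimension at least three. Also $G$ has rank at least two. The Hirsch length is at least $\dim V+\operatorname{rank}G$, which gives (ii).
\end{proof}

\section{Higher rank rigidity and $\Cstar$-uniqueness}

Our main technical result is the following.

\begin{thm}\label{thm:main}
Let $G\leq\GL_d(\ZZ)$ be abelian and neat, and let $\QQ^d$ be semisimple of length $\ell$. Suppose that every family of at most $\ell+1$ exponents is linearly independent. Then every closed $G$-invariant subset of $\RR^d/\ZZ^d$ is a finite union of translates of invariant subtori by torsion points.
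\end{thm}

We argue by induction on the length. Each step of the induction requires one more exponent to be kept bounded, so we prove a statement relative to a set $S$ of places. For two factors, Lindenstrauss and Wang \cite{LW} likewise keep one exponent bounded, using a theorem of Wang \cite{Wang}, and combine this with a controlled recurrence argument. We follow that strategy, but use neither result.

\subsection{Small sets and plaques}
Fix a neat semisimple action of $G$ on a torus, with set of places $\cP$, and an integer $q\geq2$ such that every family of at most $q$ exponents is independent. The letters $X,Y$ denote invariant subtori, and $\ell(X)$ is the length of the rational module of $X$. For $S\subset\cP$ we write $E_S(X)=\bigoplus_{v\in S}E_v(X)$, dropping $X$ when it is clear, and $E(X)=E_{\cP}(X)$. Quotients carry the quotient norms. By \eqref{eq:det}, a non-zero submodule or quotient has more than $q$ places. Consequently, in any invariant subtorus or quotient,
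\begin{equation}\label{eq:irrational}
E_S\text{ contains no non-zero rational vector if }|S|\leq q.
\end{equation}
By neatness, a subgroup of $G$ spans the same rational algebra as each of its finite index subgroups, and so has the same invariant subtori. In particular, nothing changes when $G$ is replaced by a finite index subgroup.

From now on $|S|<q$. Let $T_S=\prod_{v\in S}\KK_v^\times$, which acts on $E_S$ by scalars. The group $G$ acts cocompactly on $T_S$ through $(\chi_v)_{v\in S}$, and it acts diagonally on $X\times T_S$. Put
\[
U_S=\{a\in G\otimes\RR\mid\lambda_v(a)=0\text{ for all }v\in S\},
\]
and let $G_S$ be the intersection of $G$ with the smallest rational subspace containing $U_S$. A subgroup of $G$ is \emph{$S$-ample} if it contains a finite index subgroup of $G_S$; equivalently, $U_S$ lies within bounded distance of it. A subset of $G$ within bounded distance of $U_S$ is \emph{bounded in $T_S$}, that is, its image there is relatively compact.

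\begin{defi}
A subset of $X\times T_S$ is \emph{small} if it lies in a finite union of the closed invariant sets
\[
Z(N,R)=\{(x+tw,t)\mid x\in N,\ t\in T_S,\ w\in E_S(X),\ |w|\leq R\}.
\]
Here $R>0$ and $N=Y+X[k]$, where $Y\subsetneq X$ is an invariant subtorus and $X[k]$ is the $k$-torsion. A \emph{plaque} with \emph{direction} $H$ is a set $(x+H)\times\{t\}$, where $H$ is any subtorus. The plaque, or $H$, \emph{spans} the smallest invariant subtorus containing $H$. A point of $X$ is \emph{special} if it is the sum of a torsion point and a vector in $E_S(X)$.
\end{defi}

If $X=0$, then only the empty set is small.

\begin{lem}\label{lem:plaques}
\begin{itemize}
\item[(i)] Every sequence of subtori has a subsequence converging, in the Hausdorff metric, to a subtorus that contains all terms of the subsequence.
\item[(ii)] Let $F\subset X\times T_S$ be closed and invariant under an $S$-ample group $G_1$. If $F$ contains a plaque with direction $H$, then it contains one whose direction is $G_S$-invariant and contains $gH$ for some $g\in G_1$.
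\item[(iii)] If $H$ spans $Y$ and $t\in T_S$, then for almost every $y\in H$ the point $(y,t)$ lies in no small subset of $Y\times T_S$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Along a subsequence, the annihilators converge pointwise to a subgroup $B\leq\widehat X$ with torsion free quotient. Being finitely generated, $B$ is eventually contained in them. So the subtori eventually lie in $B^\perp$, and their Haar measures converge to that of $B^\perp$.

(ii) Among the plaques in $F$ whose direction contains some $gH$, choose one with direction $H'$ of maximal dimension. Let $Q$ consist of the elements of $G_1$ within a fixed large distance of $U_S$. If $\{gH'\mid g\in Q\}$ were infinite, then (i) would produce a limit plaque of larger dimension. So $Q$ lies in finitely many cosets of the stabilizer of $H'$. This stabilizer is therefore $S$-ample, and $H'$ is $G_S$-invariant.

(iii) For each of the countably many subgroups $N<Y$ in the definition, the image of $H$ in $Y/N$ is a non-trivial subtorus. By \eqref{eq:irrational} its Lie algebra is not contained in $E_S$, so it meets the image of $E_S$ in a null set.
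\end{proof}

\subsection{Moving away from a subtorus}
We need to move a point away from a subtorus $Y$ while keeping its component along $Y$ away from a given small set. The next lemma provides one step of such a path. It is in the spirit of the recurrence argument in \cite{LW} and of Margulis's argument on divergent orbits in \cite{TW}.

Fix $R>0$ and subgroups $N_1,\dots,N_\nu<Y$ as in the definition of small sets, with quotient maps $\pi_i$. For $(y,t)\in Y\times T_S$, let $\cW(y,t)$ be the set of pairs $(i,w)$ such that $w\in E(Y/N_i)$ lifts $\pi_i(y)$ and its $E_S$-component satisfies $|t^{-1}w_S|\leq R+1$. For $a\in U_S$ put
\[
\|w\|_a=\max_{u\notin S}e^{\lambda_u(a)}|w_u|,\qquad d_{y,t}(a)=\inf\{\|w\|_a\mid(i,w)\in\cW(y,t)\},
\]
where $\inf\emptyset=\infty$.

\begin{lem}\label{lem:step}
Suppose $\ell(Y)+|S|\leq q-2$, and let $\Omega\subset T_S$ be compact. There are $\tau,\eps_0>0$ and a finite set $\cD\subset U_S$ with the following property. If $(y,t)\in Y\times\Omega$, $0<\eps\leq\eps_0$, $d_{y,t}(a)\geq\eps$, and $v,v'\notin S$ are distinct places, then some $b\in\cD$ satisfies
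\[
\lambda_v(b)=2\tau,\qquad\lambda_{v'}(b)=\tau,\qquad d_{y,t}(a+b)\geq\eps.
\]
\end{lem}
\begin{proof}
View the $\pi_i$ as maps of rational modules. Whenever $\Phi\subset\{1,\dots,\nu\}$ and $\pi_i$ vanishes on $\bigcap_{h\in\Phi}\ker\pi_h$, use semisimplicity to fix a relation
\begin{equation}\label{eq:relation}
\pi_i=\sum_{h\in\Phi}c_h\pi_h
\end{equation}
with rational equivariant maps $c_h$. Let $\beta\geq2$ bound all the sums $\sum_h\|c_h\|$, and choose $\tau>0$ with $e^\tau\geq\beta^{\nu|\cP|}$.

For distinct $v,v'\notin S$ and $C\subset\cP\setminus S$ with $|C|\leq\ell(Y)$, the set $S\cup C\cup\{v,v'\}$ has at most $q$ elements. So we can choose $b(C,v,v')\in U_S$ on which $\lambda_v$ equals $2\tau$ and $\lambda_u$ equals $\tau$ for all $u\in(C\cup\{v'\})\setminus\{v\}$. Let $\cD$ be the set of these vectors, and let $B=\max\{|\lambda_u(b)|\mid u\in\cP,\ b\in\cD\}$.

Call $(i,w)\in\cW(y,t)$ \emph{active} if $\|w\|_a<e^B\eps$. Inactive pairs satisfy $\|w\|_{a+b}\geq\eps$ for every $b\in\cD$. We claim that, for small $\eps_0$, each $i$ has at most one active lift $w_i$, and that $w_i=\sum_hc_hw_h$ whenever all indices in \eqref{eq:relation} have active lifts. Indeed, in either case the difference $z$ of the two vectors in question lies in one of finitely many fixed invariant rational lattices. Choose $g\in G$ within a fixed distance of $a$. Then $gz$ lies in the same lattice, its $E_S$-component is uniformly bounded, and its other components are $O(\eps)$. By discreteness and \eqref{eq:irrational}, $z=0$ once $\eps_0$ is small enough.

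Let $I$ be the set of indices with an active lift. There are at most $\nu|\cP|$ numbers $m_{i,u}=e^{\lambda_u(a)}|(w_i)_u|$ with $i\in I$ and $u\notin S$. Hence there is $\theta\in[\beta^{-\nu|\cP|}\eps,\eps]$ such that none of them lies in $[\theta/\beta,\theta)$. Put
\[
\Phi_u=\{i\in I\mid m_{i,u}<\theta\}.
\]
By the claim and the choice of $\theta$, if $i\in I$ and $\pi_i$ vanishes on $\bigcap_{h\in\Phi_u}\ker\pi_h$, then $i\in\Phi_u$. Moreover $\bigcap_{u\notin S}\Phi_u=\emptyset$, because $d_{y,t}(a)\geq\eps\geq\theta$.

Successively choose places $u_j\notin S$ and indices $i_j\in(I\cap\Phi_{u_1}\cap\dots\cap\Phi_{u_{j-1}})\setminus\Phi_{u_j}$, until the intersection becomes empty after $n$ choices. Since $i_{j+1},\dots,i_n\in\Phi_{u_j}$, the map $\pi_{i_j}$ does not vanish on $\bigcap_{h>j}\ker\pi_{i_h}$. These intersections, for $0\leq j\leq n$, form a strictly increasing chain of submodules, so $n\leq\ell(Y)$. Let $C=\{u_1,\dots,u_n\}$ and $b=b(C,v,v')$. Each $i\in I$ has $m_{i,u}\geq\theta$ for some $u\in C$, and therefore $\|w_i\|_{a+b}\geq e^\tau\theta\geq\eps$.
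\end{proof}

\begin{lem}\label{lem:escape}
Let $Y\subset X$ satisfy $\ell(Y)+|S|\leq q-2$, let $E'$ be an invariant complement of $E(Y)$ in $E(X)$, and let $G_1$ be $S$-ample. Suppose that $(y_n,t_n)\in Y\times T_S$ converges to a point lying in no small subset of $Y\times T_S$, and that $\delta_n\in E'\setminus E_S$ tends to $0$. Put
\[
M=\bigcap_{k\geq1}\overline{\bigcup_{n\geq k}G_1(y_n+\delta_n,t_n)}.
\]
Then there are $v\notin S$ and $0\neq e_v\in E'\cap E_v$ such that
\[
F_v=\{(y,t,s)\in Y\times T_S\times\KK_v^\times\mid(y+se_v,t)\in M\}
\]
is not small in $Y\times T_{S\cup\{v\}}$.
\end{lem}
\begin{proof}
Pass to a subsequence along which the non-empty set $J=\{v\notin S\mid\delta_{n,v}\neq0\}$ is constant and $\delta_{n,v}/|\delta_{n,v}|$ converges to some $e_v$ for each $v\in J$. Suppose that all $F_v$, $v\in J$, are small. Choose $N_1,\dots,N_\nu$ and $R$ such that each $F_v$ lies in $\bigcup_iZ(N_i,R)$, formed in $Y\times T_{S\cup\{v\}}$. Apply Lemma \ref{lem:step} to these data and a compact set containing all $t_n$, and let $B$ be as in its proof.

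Write $d_n=d_{y_n,t_n}$. If $d_n(0)$ tended to $0$ along a subsequence, then the limit of $(y_n,t_n)$ would lie in some $Z(N_i,R+1)\subset Y\times T_S$. So we may fix $0<\eps\leq\eps_0$ with $d_n(0)\geq\eps$ for large $n$. Choose $B'$ such that for each $a\in U_S$ some $g\in G_1$ has $|\lambda_u(g)-\lambda_u(a)|\leq B'$ for all $u$. Finally choose $\kappa>0$ with
\begin{equation}\label{eq:kappa}
\kappa Re^{B+2B'}<\eps.
\end{equation}

For fixed large $n$, put $f_u(a)=\lambda_u(a)+\log(|\delta_{n,u}|/\kappa)$ for $u\in J$, and $f=\max_{u\in J}f_u$. Let $k=|J|$ and define
\[
\rho_0=-f(0),\qquad\rho_j=\sqrt{\rho_{j-1}}\quad(0<j<k),\qquad\rho_k=0.
\]
For $j<k$ we have $\rho_j\to\infty$ as $n\to\infty$. We build a path in $U_S$ from $0$ in $k$ stages, keeping $d_n\geq\eps$ throughout.

Stage $j$ starts at a point where $-\rho_{j-1}\leq f\leq-\rho_{j-1}+B$. Let $v\in J$ attain the maximum there. If $j<k$, choose a place $v'\in J\setminus\{v\}$ that has not yet been discarded, and \emph{discard} it. If $j=k$, choose any $v'\notin S\cup\{v\}$. Apply Lemma \ref{lem:step} with this pair repeatedly, and stop as soon as $f\geq-\rho_j$. At that point $f\leq-\rho_j+B$.

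Each step raises $f_v$ by $2\tau$, so stage $j$ has at most $\rho_{j-1}/(2\tau)+1$ steps. For $j<k$, the place $v'$ discarded in stage $j$ therefore has $f_{v'}\leq-\rho_{j-1}/2+B+\tau$ at the end of that stage. All later stages together change $f_{v'}$ by $O(\rho_j)=O(\sqrt{\rho_{j-1}})$. Let $a_n$ be the endpoint of the path. Exactly one place of $J$ is never discarded, and along a subsequence it is a fixed place, which we now call $v$. We have shown that
\[
d_n(a_n)\geq\eps,\qquad f_u(a_n)\to-\infty\ \text{ for }u\in J\setminus\{v\},\qquad0\leq f_v(a_n)\leq B.
\]

Approximate $a_n$ by $g_n\in G_1$ as above, and put $s_n=\chi_v(g_n)|\delta_{n,v}|$. Then $\kappa e^{-B'}\leq|s_n|\leq\kappa e^{B+B'}$, and $(g_n)$ is bounded in $T_S$. Along a subsequence, $(g_ny_n,g_nt_n,s_n)\to(y,t,s)$ and $g_n\delta_n\to se_v$. Hence $(y,t,s)\in F_v$. For some $i$, the point $\pi_i(y)$ thus has a lift $tw'+sw''$ with $w'\in E_S$ and $w''\in E_v$ of norm at most $R$. Choose lifts $w_n$ of $\pi_i(g_ny_n)$ converging to it. For large $n$ we have $(i,g_n^{-1}w_n)\in\cW(y_n,t_n)$, so
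\[
\eps\leq\limsup_n\|g_n^{-1}w_n\|_{a_n}\leq e^{B'}|sw''|\leq\kappa Re^{B+2B'}.
\]
This contradicts \eqref{eq:kappa}.
\end{proof}

\subsection{Lines and special points}
The next two lemmas are relative versions of the two steps in the theorems of Furstenberg and Berend. The difference set argument in the second follows \cite{Fur,Bos}.

\begin{lem}\label{lem:lines}
Let $|S|\leq q-2$ and $v\notin S$, and let $M\subset X\times T_S$ be closed and invariant under an $S$-ample group $G_1$. Suppose that $M$ contains $(x+e+H)\times\{t\}$, where $x$ is special, $0\neq e\in E_v$, and $H$ is $G_{S\cup\{v\}}$-invariant. Then $M$ contains a plaque whose direction contains both $gH$, for some $g\in G_1$, and the image of a real line in $\KK_ve$.
\end{lem}
\begin{proof}
Write $x=p+w$ with $p$ torsion and $w\in E_S$. Let $W$ be a simple submodule having $v$ as a place. It has another place $u\notin S\cup\{v\}$, and $\lambda_u\neq0$ on $U_{S\cup\{v\}}$. The stabilizer of $p$ in $G_1\cap G_{S\cup\{v\}}$ is $(S\cup\{v\})$-ample, so it contains a sequence which converges in $T_{S\cup\{v\}}$ and along which $\lambda_u$ increases strictly. The quotients $h_n$ of consecutive terms tend to $1$ in $T_{S\cup\{v\}}$ and act non-trivially on $W$. Since $W$ is simple, $\chi_v(h_n)\neq1$.

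Let $\eta>0$. As $\lambda_v\neq0$ on $U_S$, we can choose $k_n\in G_1$ within a fixed distance of $U_S$ such that
\[
c\eta\leq|k_n(h_n-1)e|\leq\eta.
\]
The distance and the constant $c>0$ are independent of $n$ and $\eta$. Along a subsequence,
\[
k_n(x+e,t)\to(x_\eta,t_\eta),\qquad k_n(h_n-1)e\to z_\eta\in\KK_ve,\qquad k_nH\to H_\eta,
\]
the last limit being as in Lemma \ref{lem:plaques}\,(i). For fixed $j\in\ZZ$ we have $k_n(h_n^j-1)w\to0$ and $k_n(h_n^j-1)e\to jz_\eta$. Applying $k_nh_n^j$ to the given plaque therefore shows that
\[
(x_\eta+\ZZ z_\eta+H_\eta)\times\{t_\eta\}\subset M,\qquad0<|z_\eta|\leq\eta.
\]
The $t_\eta$ stay in a compact set. Let $\eta\to0$ along a sequence for which $x_\eta$, $t_\eta$, $z_\eta/|z_\eta|$ and $H_\eta$ converge, say to $x_0,t_0,z_0,H_0$. Then $M$ contains $(x_0+\overline{\RR z_0+H_0})\times\{t_0\}$, and $H_0$ contains some $k_nH$.
\end{proof}

\begin{lem}\label{lem:special}
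Let $|S|\leq q-2$, and let $F\subset X\times T_S$ be closed and $G$-invariant. If $F$ contains a plaque with direction $H$, then it contains a plaque $(x+H')\times\{t\}$ with $x$ special and with $H'$ a $G_S$-invariant subtorus containing some $gH$.
\end{lem}
\begin{proof}
Lemma \ref{lem:plaques}\,(ii) gives such a plaque, except that $x$ need not be special. We may replace $(x,t)$ by any point of its $G_S$-orbit closure. So it suffices to show that every $G_S$-orbit closure contains a point with special first coordinate.

By semisimplicity, there are $G_S$-equivariant endomorphisms $\varpi_i$ of $X$ whose images are $G_S$-simple subtori and whose sum is multiplication by a positive integer. If all $\varpi_i(x)$ are special, then so is $x$. If one $\varpi_i(x)$ is special, this remains true throughout the orbit closure of $(x,t)$, because a sequence bounded in $T_S$ is bounded on $E_S$. Treating the $\varpi_i$ one after another, we may thus assume that $x$ lies in a $G_S$-simple subtorus $X_1$. Suppose that $F_0=\overline{G_S(x,t)}$ has no point with special first coordinate.

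Let $F_1\subset F_0$ be non-empty, closed and invariant under a finite index subgroup $G_1\leq G_S$. We claim that the closed $G_1$-invariant set
\[
D=\{(x'-x'',t')\mid(x',t'),(x'',t')\in F_1\}
\]
contains a set of the form $X_1\times\{t'\}$. Fix a non-zero rational vector tangent to $X_1$. By \eqref{eq:irrational} it has a non-zero component at some $u\notin S$. Take $(x_1,t_1)\in F_1$, and choose $g_n\in G_1$ such that $g_n(x_1,t_1)$ converges and $\lambda_u(g_n)$ increases strictly. Then $g_{n+1}-g_n$ is non-zero on $X_1$, so by simplicity it is invertible on the Lie algebra of $X_1$. Choose lifts $\delta_n\to0$ of $(g_{n+1}-g_n)x_1$ in this Lie algebra.

If $\delta_n\in E_S$, then $\delta_n=(g_{n+1}-g_n)w$ for some $w\in E_S$ tangent to $X_1$. Then $x_1-w$ is torsion, which is excluded. So Lemma \ref{lem:escape} applies, with $Y=0$, to the sequence $(\delta_n,g_nt_1)$. The resulting set $M$ lies in $D$, since $g_{n+1}g_n^{-1}\to1$ in $T_S$ and $X_1$ is compact. Thus $D$ contains a point $(e,t')$ with $0\neq e\in E_v$ and $v\notin S$. By Lemmas \ref{lem:lines} and \ref{lem:plaques}\,(ii), $D$ contains a plaque with non-trivial $G_S$-invariant direction. This direction must be $X_1$, which proves the claim.

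For every torsion point $p\in X_1$, the set $\{(x',t')\in F_1\mid(x'+p,t')\in F_1\}$ is therefore non-empty. It is again closed and invariant under a finite index subgroup of $G_S$. Starting from $F_0$ and repeating this for all $p\in X_1[n]$, we find $(x_n+X_1[n])\times\{t_n\}\subset F_0$. Since $t_n\in\overline{G_St}$, we may apply elements of $G_S$ to arrange that $t_n\to t$. Letting $n\to\infty$ gives $(0,t)\in F_0$, a contradiction.
\end{proof}

\subsection{Proof of the rigidity theorem and consequences}

\begin{prop}\label{prop:relative}
If $\ell(X)+|S|\leq q-1$, then every closed $G$-invariant set $F\subset X\times T_S$ is small or contains a plaque spanning $X$.
\end{prop}
\begin{proof}
We use induction on $\ell(X)$, simultaneously for all $S$ and all finite index subgroups of $G$. The case $X=0$ is trivial. Let $X\neq0$, so that $|S|\leq q-2$, and suppose that $F$ is not small. Choose invariant small sets $Z_1\subset Z_2\subset\cdots$ such that each small set lies in one of them, and put
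\[
F^*=\bigcap_n\overline{F\setminus Z_n}\subset F.
\]
This set is closed and invariant, and it is non-empty by cocompactness. Choose a plaque in $F^*$ whose span $Y$ has maximal dimension, and suppose that $Y\neq X$. Then $\ell(Y)+|S|\leq q-2$.

By Lemma \ref{lem:special} and maximality, we may take this plaque to be $(p+tw+H)\times\{t\}$, with $p$ torsion and $w\in E_S$. Choose $y\in H$ as in Lemma \ref{lem:plaques}\,(iii), and points $(x_n,t_n)\in F\setminus Z_n$ converging to $(p+tw+y,t)$. For an invariant complement $E'$ of $E(Y)$, write
\[
x_n=p+t_nw+y_n+\delta_n,\qquad y_n\to y\text{ in }Y,\qquad\delta_n\to0\text{ in }E'.
\]
The points $(x_n,t_n)$ with $\delta_n\in E_S$ all lie in a single set $Z(Y+X[k],R)$, so there are only finitely many such $n$. Replace $G$ by the stabilizer of $p$, and apply Lemma \ref{lem:escape} with $G_1=G$ to obtain $M$, $v$, $e_v$ and $F_v$. The map $(x',t')\mapsto(p+t'w+x',t')$ is equivariant, so it sends $M$ into $F^*$. It also preserves directions of plaques.

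The closed invariant set $F_v\subset Y\times T_{S\cup\{v\}}$ is not small, so by induction it contains a plaque spanning $Y$. We may take this plaque to be
\[
(p'+w'+w''+H')\times\{(t',s)\},
\]
with $p'$ torsion, $w'\in E_S(Y)$, $w''\in E_v(Y)$, and $H'$ invariant under $G_{S\cup\{v\}}$. This is trivial if $Y=0$. Otherwise $|S\cup\{v\}|\leq q-2$, and it follows from Lemma \ref{lem:special}.

Hence $M$ contains $(p'+w'+e+H')\times\{t'\}$, where $e=w''+se_v\in E_v\setminus E(Y)$. By Lemma \ref{lem:lines}, $M$ contains a plaque whose direction contains some $gH'$ and a line not tangent to $Y$. So $F^*$ contains a plaque whose span is strictly larger than $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $q=\ell+1$ and $S=\emptyset$, so that $G_S=G$. Let $F$ be a closed invariant subset of an invariant subtorus $X$. If $F$ contains a plaque spanning $X$, then $F=X$ by Lemma \ref{lem:plaques}\,(ii). Otherwise, by Proposition \ref{prop:relative}, $F$ is covered by finitely many sets $p+Y$ with $p$ torsion and $Y\subsetneq X$. Each $(F-p)\cap Y$ is invariant under a finite index subgroup of $G$, and induction on the dimension completes the proof.
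\end{proof}

We now return to group rings. Together with Theorem \ref{thm:reduction} and Corollary \ref{cor:nonunique}, the following corollary completes the proof of Theorem \ref{thm:B}.

\begin{cor}\label{cor:unique}
In the setting of Theorem \ref{thm:B}, the ring $\CC\Gamma$ is $\Cstar$-unique in each of the following cases:
\begin{itemize}
\item[(i)] $V$ is simple, $r\geq2$, and no exponent is zero.
\item[(ii)] $V$ is semisimple, and every family of at most $\ell+1$ exponents is independent.
\end{itemize}
\end{cor}
\begin{proof}
By Theorem \ref{thm:reduction}, it suffices to show that $G$ acts rigidly. A finite union of cosets of proper subtori is thin, being annihilated by a product of elements $a-c\in\CC A$ with $a\in A$ non-trivial and $c\in\CC$. So (ii) follows from Theorem \ref{thm:main}.

For (i) we use Berend's theorem \cite{Ber}, in the form stated in \cite[Theorem 1.1]{LW}. It says that all proper closed invariant sets of a free abelian group of toral automorphisms are finite, provided that the rank is at least two, every common eigenvector is expanded by some element, and some element has all its non-zero powers irreducible over $\QQ$. The first two conditions follow from our hypotheses. For the third, take $g$ on which the joint eigenvalues are pairwise distinct, as in Section \ref{sec:neat}.
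\end{proof}

\begin{cor}\label{cor:fields}
Let $K$ be a number field of unit rank $r$, let $m\geq1$, and let $\Gamma=\cO_K^m\rtimes\cO_K^\times$. Put $\ell=2m$ if $K$ is a CM field and $\ell=m$ otherwise. Then $\CC\Gamma$ is $\Cstar$-unique if and only if $\ell<r$.
\end{cor}
\begin{proof}
Let $G\leq\cO_K^\times$ be neat of finite index, and take $\Lambda=\cO_K^m\rtimes G$. Then $A=\Fitt(\Lambda)=\cO_K^m$. The field $K_0=\QQ(G)$ has unit rank $r$, so exactly one archimedean place of $K$ lies over each archimedean place of $K_0$. Hence either $K_0=K$, or $K$ is a CM field and $K_0$ is its maximal real subfield. For a CM field the second case does occur, since $u/\bar u$ is a root of unity for every unit $u$ and $G$ is neat.

Thus $V\cong K_0^\ell$ has $r+1$ places, and any $r$ of the exponents are independent by Dirichlet's unit theorem. If $\ell<r$, then Corollary \ref{cor:unique}\,(ii) gives uniqueness. If $r=0$, then Corollary \ref{cor:fc} gives non-uniqueness. If $\ell\geq r\geq1$, partition the places into singletons. Condition (a) of Proposition \ref{prop:partition} holds by \eqref{eq:det}, and (b) holds by independence. So the submodule $K_0^r\subset V$ is not rigid, and $\CC\Gamma$ is not $\Cstar$-unique by Lemma \ref{lem:permanence} and Proposition \ref{prop:necessary}.
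\end{proof}

\end{document}
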